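# Settling the Round Complexity of Approximate Matchings in the Broadcast Congested Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

In the **broadcast congested clique**, also called the distributed sketching or shared blackboard model, each vertex of an $n$-vertex graph knows only its own neighbors and broadcasts one short message per round. Assadi, Kol, and Zhang proved that an $O(1)$-approximate maximum matching requires $\Omega(\log\log n)$ rounds when messages have $\operatorname{polylog} n$ bits. The fastest known protocols used nearly $\log n$ rounds. We close this gap.

- For every fixed $\varepsilon>0$, we find a $(1+\varepsilon)$-approximate maximum matching in $O(\log\log n)$ rounds with $O(\log n)$-bit messages. This is optimal, and it extends to a tight tradeoff between rounds and message length.
- We find a maximal matching in $O(\sqrt{\log n/\log\log n})$ rounds with $\operatorname{polylog} n$-bit messages.

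The first result strengthens the $O(\log\log n)$-round graph sketching algorithm of Assadi, Behnezhad, Konrad, Naidu, and Sundaresan, whose sketches are short only on average over the vertices. Our main tool is a one-round protocol that approximates a randomly sampled subgraph in operator norm, although that subgraph has far too many edges to be transmitted.

## 1 Introduction

We study the following model. Every vertex of a graph $G=(V,E)$ with $V=[n]$ is a player who knows the names of its neighbors. In each round, all players simultaneously broadcast at most $b$ bits, where $b$ is the **bandwidth**. Players have shared randomness and unrestricted local computation. The answer must be determined by the broadcasts and the shared randomness.

This is the model underlying the vertex-based graph sketches of Ahn, Guha, and McGregor [AGM12]. The following is known about matchings in it.

- Classical algorithms [II86, Lub86] find a maximal matching in $O(\log n)$ rounds. With polylogarithmic bandwidth, edge sampling in the style of [LMSV11] improves this to $O(\log n/\log\log n)$. Recently, an $O(\log n/\log^2\log n)$-round approximation algorithm was obtained in the LOCAL model [Dav26].
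- Suppose that only one side of a bipartite graph may speak, as in the matching markets of [DNO14]. Then $\Omega(\log n/\log\log n)$ rounds are necessary for an $O(1)$-approximation [BO17], improving on [ANRW15].
- When all vertices speak, one round is insufficient for maximal matching [AKO20]. More generally, $\Omega(\log\log n)$ rounds are necessary even for an $O(1)$-approximation [AKZ22].
- If a vertex may send different messages to different recipients, $O(\log\log n)$ rounds suffice [GGKMR18, BHH19]. These algorithms route polynomially many edges out of individual vertices.
- The algorithm of [ABKNS24] finds an $O(1)$-approximation using $O(\log\log n)$ rounds of sketches of **total** size $n\cdot\operatorname{polylog}n$. This settled the problem for dynamic streams. However, some vertices must describe about $\sqrt n$ edges in a single round.

To our knowledge, the situation before this work was therefore:

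> *With polylogarithmic bandwidth for every vertex, approximate matching needs at least order $\log\log n$ rounds, and the best protocols use $\log n/\operatorname{poly}(\log\log n)$ rounds.*

### 1.1 Our Contributions

Our main result is that the lower bound is the truth.

> **Result 1.** For every fixed $\varepsilon>0$, a $(1+\varepsilon)$-approximate maximum matching can be found, in expectation, in $O(\log\log n)$ rounds with bandwidth $O(\log n)$. For every bandwidth $\log n\le b\le\sqrt n$, the round complexity of this problem is
> $$\Theta\Big(\log\frac{\log n}{\log b}\Big).$$

The upper bound is new, and the matching lower bound is that of [AKZ22]. Thus the $O(\log\log n)$ round complexity previously achieved with all-to-all routing is already achievable when each vertex broadcasts a constant number of words per round. In view of [BO17], Result 1 also shows that two-sided matching markets need exponentially less interaction than one-sided markets.

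The same method gives a polynomial improvement for maximal matching.

> **Result 2.** With bandwidth $\operatorname{polylog}n$, a maximal matching can be found in $O(\sqrt{\log n/\log\log n})$ rounds with high probability. A $(2+o(1))$-approximate vertex cover can be found, in expectation, in $O(\log\log n)$ rounds.

We do not determine the complexity of maximal matching, for which the lower bound of [AKZ22] is $\Omega(\log\log n)$. We treat only unweighted graphs, and we do not optimize constants, local running time, or the dependence on $\varepsilon$.

**Remark 1.** Each message in the protocol for Result 1 is derived from counts, publicly weighted sums over neighbors, and random neighbors in public sets. For weighted sampling, one first rounds the weights to powers of two. All of these can be obtained from linear sketches with $\operatorname{polylog}n$ bits per vertex [JST11]. The protocol therefore also recovers the unweighted dynamic streaming algorithm of [ABKNS24], without using maximal independent sets.

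### 1.2 Our Techniques

**Simulation on a sample.** We reduce the maximum degree polynomially by solving a problem on a random sample of the vertices. This idea comes from round compression [CLMMOS18, GGKMR18] and also underlies [ABKNS24]. The problem we solve is a regularized matrix scaling equation, chosen because an operator-norm approximation of the sampled graph suffices to solve it.

**Learning the sample.** We estimate the leading singular subspaces of the sampled graph from paths of length two, as in one-sided matrix completion [CLV23, SZ23]. We then project a sparse edge sample onto these subspaces, a standard device in spectral algorithms [McS01]. The new point is that vertices *outside* the sample can supply the paths. This yields polynomially small error on every graph, with no rank or eigenvalue-gap assumption, from a constant number of words per vertex.

**Rounding and boosting.** Result 2 uses a lossless rounding procedure based on sampling by edge strength [BK15] and on the sketches of [AGM12, GMT15]. The step from an $O(1)$-approximation to a $(1+\varepsilon)$-approximation is McGregor's [McG05].

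## 2 Technical Overview

This section is informal and is not used in the proofs.

**The obstacle.** Let $\Delta$ be the maximum degree, and sample each vertex with probability $1/\sqrt\Delta$. If everyone knew the sampled subgraph, they could solve a fractional matching problem on it. Every other vertex could then infer its own part of the solution from its sampled neighbors.

However, a sampled vertex may have $\sqrt\Delta$ sampled neighbors. These edges are known only to their endpoints, who lack the bandwidth to report them.

**What the other vertices know.** Let $Z$ be the normalized adjacency matrix of the sample. Its Gram matrix $ZZ^{\mathsf T}$ counts paths of length two whose middle vertex is sampled. Up to scaling and a small error, we get the same matrix by allowing *any* middle vertex.

So let every vertex report two random sampled neighbors. A sampled vertex of degree about $\Delta$ then appears in about $\sqrt\Delta$ reports. This is enough to estimate $ZZ^{\mathsf T}$ with error $\Delta^{-\Omega(1)}$.

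**From the Gram matrix to the graph.** The Gram matrix identifies the leading singular subspaces of $Z$, but it does not determine how $Z$ acts on them. To learn this, let every sampled vertex report one of its edges in the sample. This gives an unbiased but very noisy estimate of $Z$.

Each row of $Z$ has small Euclidean norm, so every coordinate vector is nearly orthogonal to the leading subspaces. Projecting onto those subspaces therefore removes almost all the noise while preserving $Z$.

**Using the estimate.** We look for weights $q_v$ such that the edge values $q_uq_v/D$ give each vertex $v$ total load $1-q_v$. Here $D=\Delta^{1-\Omega(1)}$. A vertex with small $q_v$ is almost fully matched, while a vertex with large $q_v$ has few neighbors of large weight. Removing the well-matched vertices therefore reduces the degree polynomially.

The equation is stable, so our estimate solves it at all but a $\Delta^{-\Omega(1)}$ fraction of the vertices. An approximation algorithm can discard the exceptions. For maximality, we instead repeat the step until no exceptions remain.

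## 3 Preliminaries

**Notation.** We write $\mu(G)$ for the maximum matching size and $N(v)$ for the neighborhood of $v$. The norm $\|\cdot\|$ is Euclidean for vectors and the operator norm for matrices. We use the bound $\|X\|^2\le(\text{maximum row sum})\cdot(\text{maximum column sum})$ for nonnegative matrices $X$.

An object is **public** if the broadcasts and shared randomness determine it. We assume that $n$ is sufficiently large. "With high probability" means with probability at least $1-n^{-c}$, where $c$ can be made any constant by adjusting the other constants.

**Fractional matchings.** For $x\in\mathbb R_{\ge0}^E$, the **load** of $v$ is $x(v)=\sum_{e\ni v}x_e$. The vector $x$ is a fractional matching if all loads are at most $1$. Its size is $|x|=\sum_e x_e$, and the **slack** of $v$ is $s_v=1-x(v)$. In a bipartite graph, every fractional matching is a convex combination of matchings.

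### 3.1 Concentration Inequalities

Besides the Chernoff and Hoeffding bounds, we use the matrix Bernstein inequality.

**Proposition 3.1 ([Tro12]).** Let $Y_i$ be independent random matrices with at most $n$ rows and columns. Suppose that $\|Y_i\|\le R$ always, and that $\|\sum_i\mathbb E\,Y_iY_i^{\mathsf T}\|$ and $\|\sum_i\mathbb E\,Y_i^{\mathsf T}Y_i\|$ are at most $\nu$. Then, with high probability,
$$\Big\|\sum_i(Y_i-\mathbb EY_i)\Big\|=O\big(\sqrt{\nu\log n}+R\log n\big).$$

### 3.2 Sketching Toolkit

A weighted graph is **$k$-connected** if every cut has weight at least $k$. The maximal vertex sets inducing $k$-connected subgraphs partition the vertices, and are called the **$k$-strong components**. The **strength** of an edge is the largest $k$ for which the edge lies inside such a component [BK15].

**Proposition 3.2 ([KS96]).** For every integer $\alpha\ge1$, a $k$-connected weighted graph on at most $n$ vertices has $O(n^{2\alpha})$ cuts of weight at most $\alpha k$.

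**Proposition 3.3 ([AGM12, GMT15]).** One round with bandwidth $\kappa\cdot\operatorname{polylog}n$ suffices to recover, with high probability, all edges of strength at most $\kappa$ in an unweighted graph.

### 3.3 The Known Lower Bound

**Proposition 3.4 ([AKZ22]).** Any $r$-round randomized protocol that finds a constant-factor approximate maximum matching in expectation needs bandwidth $\Omega(n^{1/20^{r+1}})$.

## 4 The Upper Bound for Approximate Matching

The following theorem, together with Proposition 3.4, gives Result 1.

**Theorem 1.** Fix $\varepsilon>0$. For every $\log n\le b\le\sqrt n$, there is a protocol with bandwidth $b$ and $O(\log(\log n/\log b))$ rounds that always outputs a matching $M$ and satisfies
$$\mathbb E|M|\ge(1-\varepsilon)\mu(G).$$
With bandwidth $O(\log^2n)$ and $O(\log\log n)$ rounds, the same guarantee on $|M|$ holds with high probability.

Throughout, $\Delta$ is a public upper bound on the maximum degree of the current graph. In Sections 4.1–4.4, we assume $\Delta_0\le\Delta\le n$, where $\Delta_0:=\log^{100}n$. We set
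$$d=\sqrt\Delta,\qquad \sigma=\Delta^{1/1000},\qquad \tau=\sigma^4,\qquad D=\Delta/\tau,\qquad \eta=\Delta^{-1/20}=\sigma^{-50}.$$

### 4.1 A Stable Equation for Fractional Matching

For a square matrix $K$ and a vector $q$, define the **residual**
$$r_K(q)_v:=q_v\big(1+(Kq)_v\big)-1.$$
Let $I:=[1/(1+\tau),1]$.

**Lemma 4.1.** Let $K$ be symmetric and entrywise nonnegative.

1. If the row sums of $K$ are at most $\tau$, then $r_K(q^*)=0$ for some vector $q^*$ with entries in $I$.
2. For any $q,q'$ with entries in $I$, we have $\|q-q'\|\le(1+\tau)\|r_K(q)-r_K(q')\|$.

*Proof.* For the first part, apply Brouwer's theorem to the map $q\mapsto(1/(1+(Kq)_v))_v$, which preserves the box with side $I$.

For the second part, put $h_v=\ln q_v-\ln q'_v$. By symmetry of $K$,
$$\langle r_K(q)-r_K(q'),h\rangle=\sum_v(q_v-q'_v)h_v+\frac12\sum_{u,v}K_{uv}(q_uq_v-q'_uq'_v)(h_u+h_v).$$
Each term of the last sum is nonnegative, since $h_u+h_v=\ln(q_uq_v)-\ln(q'_uq'_v)$. The first sum is at least $\|h\|^2/(1+\tau)$. Cauchy–Schwarz now gives $\|h\|\le(1+\tau)\|r_K(q)-r_K(q')\|$. Finally, $|q_v-q'_v|\le|h_v|$. ∎

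### 4.2 Learning a Sampled Subgraph in One Round

In this subsection and the next, we work in the subgraph induced by a public vertex set $W$. Let $A$ be its adjacency matrix. Neighborhoods are taken inside $W$, and $e_i$ denotes a coordinate vector. Set $\delta=c_0\sqrt{(\log n)/d}$ for a sufficiently large constant $c_0$.

> **Algorithm 1.**
>
> 1. Choose independent public sets $S_1,S_2\subseteq W$, each containing every vertex independently with probability $1/d$.
> 2. For $t=1,2$, each $w\in W$ broadcasts $k_{w,t}=|N(w)\cap S_t|$ and two independent uniform elements $i_{w,t},j_{w,t}$ of $N(w)\cap S_t$. Each $u\in S_1$ also broadcasts a fresh uniform element $j_u$ of $N(u)\cap S_2$. Samples from empty sets are omitted.
> 3. Form the public matrices
> $$\widehat C_t=\sum_{w\in W}\frac{k_{w,t}^2}{2d^3}\big(e_{i_{w,t}}e_{j_{w,t}}^{\mathsf T}+e_{j_{w,t}}e_{i_{w,t}}^{\mathsf T}\big),\qquad \widehat Z=\sum_{u\in S_1}\frac{k_{u,2}}d\,e_ue_{j_u}^{\mathsf T}.$$
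> 4. Let $P_t$ be the orthogonal projection onto the eigenvectors of $\widehat C_t$ with eigenvalue greater than $\sqrt\delta$. Return $\widetilde Z=P_1\widehat ZP_2$.

Each vertex sends at most five names and two counts.

**Lemma 4.2.** Let $Z=A[S_1,S_2]/d$. With high probability, all $k_{w,t}$ are at most $2d$, and $\|\widetilde Z-Z\|\le\eta$.

The bound on $k_{w,t}$ follows from the Chernoff bound, because its expectation is at most $\Delta/d=d$. We prove the norm bound through three claims.

**Claim 4.3.** With high probability, $\|\widehat C_1-ZZ^{\mathsf T}\|\le\delta$ and $\|\widehat C_2-Z^{\mathsf T}Z\|\le\delta$.

*Proof.* By symmetry, it suffices to prove the first bound. Fix $S_1$ such that every $k_w:=k_{w,1}$ is at most $2d$. Let $a_w$ be the indicator vector of $N(w)\cap S_1$, and define
$$C:=d^{-3}\sum_{w\in W}a_wa_w^{\mathsf T}.$$
The row sums of $C$ are at most $\Delta\cdot2d/d^3=2$, so $\|C\|\le2$. We compare both matrices with $C$.

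First,
$$ZZ^{\mathsf T}=\sum_w Y_w,\qquad Y_w=\mathbf 1[w\in S_2]\,a_wa_w^{\mathsf T}/d^2.$$
These summands are independent, and their expectations sum to $C$. They satisfy $\|Y_w\|\le2/d$ and $\sum_w\mathbb EY_w^2\preceq(2/d)C$. Proposition 3.1 gives $\|ZZ^{\mathsf T}-C\|\le\delta/2$.

Second, let $Y'_w$ be the summand of $\widehat C_1$ belonging to $w$. These summands are independent, and $\mathbb EY'_w=a_wa_w^{\mathsf T}/d^3$. They satisfy $\|Y'_w\|\le4/d$ and
$$\mathbb E(Y'_w)^2\preceq \frac{k_w^3}{d^6}\operatorname{diag}(a_w).$$
Every vertex of $S_1$ has at most $d^2$ neighbors. Hence $\|\sum_w\mathbb E(Y'_w)^2\|\le8/d$, and Proposition 3.1 gives $\|\widehat C_1-C\|\le\delta/2$. ∎

From now on, fix $S_1,S_2,\widehat C_1,\widehat C_2$ satisfying the degree bounds and Claim 4.3. The choices $j_u$ remain independent and uniform.

**Claim 4.4.** We have $\|Z-P_1ZP_2\|\le4\delta^{1/4}$. Moreover, $\|P_te_u\|^2\le3\sqrt\delta$ for $t=1,2$ and every $u\in S_t$.

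*Proof.* Let $Q_1$ be the projection complementary to $P_1$. The eigenvalues of $\widehat C_1$ on the range of $Q_1$ are at most $\sqrt\delta$. Therefore
$$\|Q_1Z\|^2=\|Q_1ZZ^{\mathsf T}Q_1\|\le\sqrt\delta+\delta.$$
The analogous bound holds for $ZQ_2$, and the first assertion follows.

All eigenvalues of $\widehat C_1$ are at least $-\delta$, so $\sqrt\delta\,P_1\preceq\widehat C_1+\delta\,\mathrm{Id}$. Taking a diagonal entry gives
$$\sqrt\delta\,\|P_1e_u\|^2\le(ZZ^{\mathsf T})_{uu}+2\delta\le\frac2d+2\delta\le3\delta.$$
The argument for $P_2$ is the same. ∎

**Claim 4.5.** With high probability, $\|\widetilde Z-P_1ZP_2\|=O(\delta^{1/4}\sqrt{\log n}+\sqrt\delta\log n)$.

*Proof.* Put $\theta=3\sqrt\delta$. We have
$$\widetilde Z=\sum_{u\in S_1}Y_u,\qquad Y_u=\frac{k_{u,2}}d(P_1e_u)(P_2e_{j_u})^{\mathsf T}.$$
The summands are independent, and $\mathbb E\widetilde Z=P_1ZP_2$. By Claim 4.4, $\|Y_u\|\le2\theta$ and
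$$\sum_u\mathbb E\,Y_uY_u^{\mathsf T}\preceq4\theta\sum_uP_1e_ue_u^{\mathsf T}P_1=4\theta P_1.$$
Also, each $j\in S_2$ has at most $2d$ neighbors in $S_1$, so
$$\sum_u\mathbb E\,Y_u^{\mathsf T}Y_u\preceq\theta\sum_u\frac{k_{u,2}}{d^2}\sum_{j\in N(u)\cap S_2}P_2e_je_j^{\mathsf T}P_2\preceq4\theta P_2.$$
Apply Proposition 3.1. ∎

*Proof of Lemma 4.2.* Claims 4.4 and 4.5 give
$$\|\widetilde Z-Z\|=O(\Delta^{-1/16}\log n).$$
Since $\log n\le\Delta^{1/100}$, this is at most $\Delta^{-1/20}=\eta$ for large $n$. ∎

### 4.3 Solving the Equation on the Sample

Let $B=A/D$, whose row sums are at most $\tau$. Let $S$ be the disjoint union of $S_1$ and $S_2$, so a vertex in both samples appears twice. Define matrices indexed by $S$:
$$K=\tau\begin{pmatrix}0&Z\\Z^{\mathsf T}&0\end{pmatrix},\qquad \widetilde K=\tau\begin{pmatrix}0&\widetilde Z\\\widetilde Z^{\mathsf T}&0\end{pmatrix}.$$
Only $\widetilde K$ is public. It may have negative entries, so we will apply Lemma 4.1 to $K$.

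> **Algorithm 2.**
>
> 1. Run Algorithm 1.
> 2. Compute a minimizer $\tilde q$ of $\|r_{\widetilde K}(\cdot)\|$ over $I^S$, using a fixed rule for ties.
> 3. Using the $S_2$-coordinates of $\tilde q$, each $v\in W$ broadcasts
> $$q_v=\Big(1+\frac\tau d\sum_{u\in N(v)\cap S_2}\tilde q_u\Big)^{-1},$$
> rounded down to a multiple of $n^{-5}$.

**Lemma 4.6.** The public vector $q\in[0,1]^W$ satisfies $\mathbb E\|r_B(q)\|_1=O(\sigma^{-34})|W|$.

*Proof.* Fix $q^*\in I^W$ with $r_B(q^*)=0$. It does not depend on the samples. For $t=1,2$, define the sampling error
$$\xi^t_v=\frac\tau d\sum_{u\in N(v)\cap S_t}q_u^*-(Bq^*)_v.$$
It has mean zero and variance at most $(\tau/d)^2\Delta/d=\tau^2/d\le\tau^2\eta^2$.

Let $q^\circ$ be the restriction of $q^*$ to $S$. The entry of $r_K(q^\circ)$ at $v\in S_1$ is $q_v^*\xi_v^2$, where $\xi^2$ is the error vector for $S_2$. The entries in $S_2$ are symmetric. Since the samples are independent,
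$$\mathbb E\|r_K(q^\circ)\|^2\le2\tau^2\eta^2|W|/d,\qquad \mathbb E|S|=2|W|/d. \tag{1}$$

Let $\mathcal E$ be the event in Lemma 4.2. On $\mathcal E$, every $z\in I^S$ satisfies
$$\|r_K(z)-r_{\widetilde K}(z)\|\le\tau\eta\sqrt{|S|}.$$
The choice of $\tilde q$ then gives $\|r_K(\tilde q)\|\le\|r_K(q^\circ)\|+2\tau\eta\sqrt{|S|}$. By Lemma 4.1 and (1),
$$\mathbb E\big[\mathbf 1_{\mathcal E}\|\tilde q-q^\circ\|^2\big]=O(\tau^4\eta^2|W|/d). \tag{2}$$

We next pass from the sample to all of $W$. On $\mathcal E$,
$$\frac\tau d\,\|A[W,S_2]\|\le\frac\tau d\sqrt{2d\Delta}=\tau\sqrt{2d}.$$
The function $y\mapsto1/(1+y)$ is $1$-Lipschitz for $y\ge0$, and $q_v^*=1/(1+(Bq^*)_v)$. Hence
$$\|q-q^*\|\le\tau\sqrt{2d}\,\|\tilde q-q^\circ\|+\|\xi^2\|+n^{-5}\sqrt{|W|}.$$
Combining this with (2), and using $\|q-q^*\|^2\le|W|$ outside $\mathcal E$, gives
$$\mathbb E\|q-q^*\|^2=O(\tau^6\eta^2|W|).$$

Finally,
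$$r_B(q)_v=(q_v-q_v^*)(1+(Bq)_v)+q_v^*(B(q-q^*))_v,$$
so $\|r_B(q)\|\le(1+2\tau)\|q-q^*\|$. By Cauchy–Schwarz,
$$\mathbb E\|r_B(q)\|_1=O(\tau^4\eta)|W|=O(\sigma^{-34})|W|.\qquad∎$$

### 4.4 A Fractional Matching for the High-Degree Vertices

We return to the whole current graph. Call a vertex **high** if its degree exceeds $\Delta/\sigma$, and let $H$ be the set of high vertices.

The endpoints of a maximal matching cover all edges, so the current graph has at most $2\mu(G)\Delta$ edges. Consequently,
$$|H|\le4\sigma\mu(G). \tag{3}$$

A fractional matching **settles** a vertex $v$ if its slacks satisfy
$$s_v\le2/\sigma\qquad\text{or}\qquad\sum_{u\in N(v)}s_u\le\Delta/\sigma^2.$$

**Lemma 4.7.** In $O(1)$ rounds with bandwidth $O(\log n)$, we can define a fractional matching $x$ such that:

1. the value $x_e$ of every edge is a public function of its endpoints, and $x_e\le1/D$;
2. the expected number of unsettled high vertices is at most $|H|/\sigma^2$.

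*Proof.* We first define $x$. Let $W_0$ consist of $H$ and all vertices with at least $D$ neighbors in $H$. Then $|W_0|\le2\sigma^4|H|$. Let $H_1$ be the set of high vertices with at least $D$ neighbors outside $W_0$. These sets become public after $O(1)$ rounds.

Each vertex of $H_1$ announces its number of neighbors outside $W_0$ and spreads one unit evenly over the edges to them. These edges have value at most $1/D$. Each vertex outside $W_0$ has fewer than $D$ high neighbors, so its load is at most $1$. The vertices of $H_1$ have slack zero and are settled.

Run Algorithm 2 on $W=W_0\setminus H_1$, and write $r=r_B(q)$. The edge values $q_uq_v/D$ inside $W$ would give loads
$$\ell_v=q_v(Bq)_v=1-q_v+r_v.$$
To remove overloads, each $v\in W$ broadcasts $q'_v=q_v/\max(1,\ell_v)$, rounded down to a multiple of $n^{-5}$. Set $x_{uv}=q'_uq'_v/D$ inside $W$. All remaining edges have value zero. This defines a fractional matching satisfying the first property.

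The scaling removes total edge value at most $\sum_v\max(\ell_v-1,0)\le\|r\|_1$. For $v\in W$, define
$$z_v:=|r_v|+\ell_v-x(v)\ge|r_v|.$$
Then $s_v\le q_v+z_v$. Allowing for rounding, we also have
$$\sum_{v\in W}z_v\le3\|r\|_1+n^{-3}|W|.$$

Call $v\in W$ **exceptional** if $z_v>1/\sigma$ or $\sum_{u\in N(v)\cap W}z_u>D$. There are at most $(\sigma+\Delta/D)\sum_vz_v$ exceptional vertices. By Lemma 4.6, their expected number is $O(\sigma^{-26})|H|$, which is at most $|H|/\sigma^2$.

It remains to show that every nonexceptional high vertex $v\in W$ is settled. If $q_v\le1/\sigma$, then $s_v\le2/\sigma$.

Otherwise, $(Bq)_v\le(1+r_v)/q_v\le2\sigma$. The vertex $v$ has fewer than $D$ neighbors outside $W_0$, and its neighbors in $H_1$ have no slack. Therefore
$$\sum_{u\in N(v)}s_u\le D+D(Bq)_v+\sum_{u\in N(v)\cap W}z_u\le(2\sigma+2)D\le\Delta/\sigma^2.\qquad∎$$

### 4.5 The Final Protocol: Concluding the Proof of Theorem 1

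We first obtain a constant approximation.

> **Algorithm 3.** Start with $\Delta=n$ and an empty matching. While $\Delta\ge1$, perform the following phase.
>
> 1. If $\Delta\ge\Delta_0$, obtain $x$ from Lemma 4.7 and set $\Delta'=\Delta/\sigma$. Otherwise, give every edge value $x_e=1/\Delta$ and set $\Delta'=\Delta/2$.
> 2. Each vertex broadcasts at most one incident edge, choosing $e$ with probability $x_e/8$. Add a maximum matching $M'$ of these edges to the output.
> 3. Delete the endpoints of $M'$ and all vertices of load at least $1/2$.
> 4. **Discard** every remaining vertex whose degree exceeds $\Delta'$, and set $\Delta\leftarrow\Delta'$.

A phase takes $O(1)$ rounds with bandwidth $O(\log n)$. Above $\Delta_0$, each phase replaces $\Delta$ by $\Delta^{0.999}$. Below $\Delta_0$, each phase halves it. There are therefore $O(\log\log n)$ phases.

**Lemma 4.8.** The output $M$ of Algorithm 3 satisfies $\mathbb E|M|\ge\mu(G)/67$.

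*Proof.* Fix a phase and its fractional matching $x$. Suppose that $u$ broadcasts the edge $uv$. Another broadcast can touch this edge only if $v$ broadcasts an edge, or a third vertex broadcasts an edge to $u$ or to $v$. These three events each have probability at most $1/8$, independently of the choice of $u$. Thus $\mathbb E|M'|\ge|x|/16$.

At most $4|x|$ vertices have load at least $1/2$. Step 3 therefore deletes at most $66\,\mathbb E|M'|$ vertices in expectation.

If $\Delta<\Delta_0$, Step 4 discards nothing. If $\Delta\ge\Delta_0$, consider a settled vertex that survives Step 3. It and all its surviving neighbors have slack greater than $1/2$. Its remaining degree is thus at most $2\Delta/\sigma^2\le\Delta'$. Only unsettled high vertices can be discarded, and by Lemma 4.7 and (3), their expected number is at most $4\mu(G)/\sigma$.

Since $\sigma\ge\log^{0.1}n$, the expected total number of discarded vertices is $o(\mu(G))$. The deleted and discarded vertices together form a vertex cover. Hence
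$$\mu(G)\le66\,\mathbb E|M|+o(\mu(G)).\qquad∎$$

**Larger bandwidth.** If $b\ge\log^{101}n$, stop as soon as $\Delta\le b/\log n$. Broadcast all remaining edges and add a maximal matching of them. This takes $O(\log(\log n/\log b))$ rounds and preserves Lemma 4.8. For smaller $b\ge\log n$, that expression is already $\Theta(\log\log n)$.

**Boosting the approximation ratio.** We use McGregor's layered search [McG05], and include the argument to verify that it works in this model.

Write $\mu=\mu(G)$. We may run our protocol on any subgraph whose edges are recognized by their endpoints. Run it $t$ times, deleting the matched vertices after each run. The residual matching number never increases, and all runs together find at most $\mu$ edges. Thus the final residual graph has expected matching number at most $67\mu/t$.

Suppose that the current matching $M$ has size at most $(1-\varepsilon)\mu$. Comparing it with a maximum matching gives at least $\varepsilon\mu/2$ vertex-disjoint augmenting paths, each containing at most $k=\lceil2/\varepsilon\rceil$ edges of $M$.

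Choose $h\in\{0,\ldots,k\}$ uniformly. Assign each free vertex randomly to layer $0$ or layer $h+1$. If $h>0$, give each edge of $M$ a random orientation and a random layer in $\{1,\ldots,h\}$. Call these free vertices and oriented edges **nodes**. Join nodes in consecutive layers when $G$ has an edge from the exit of the first to the entry of the second. In expectation, at least $\gamma\mu$ of the chosen augmenting paths traverse the layers, where $\gamma=\gamma(\varepsilon)>0$.

Run a parallel depth-first search for $T$ steps. Initially, each node in layer $0$ is an active path. In each step:

1. Apply the $t$-fold protocol to the edges from heads of active paths to unvisited nodes in the next layer.
2. Extend every path whose head is matched. A path reaching layer $h+1$ is complete.
3. Delete every unmatched head and retreat its path.

At most $\mu$ paths survive the first step. Afterwards, there are at most $4\mu$ advances and retreats in total, since each node is visited and deleted at most once. The number of active paths never increases. Thus at most $4\mu/(T-1)$ remain active at the end.

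Consider a chosen path that traverses the layers and avoids all active and complete paths. It begins at a deleted node and ends at an unvisited node. It therefore has an edge from a deleted node to a never-visited node. That edge remained in the residual graph at the step when its first node was deleted. The chosen paths are disjoint, so the expected number of such paths is at most $67T\mu/t$.

Each active or complete path meets at most $k+2$ chosen paths. If $X$ is the number of complete paths, it follows that
$$\gamma\mu\le(k+2)\Big(\mathbb EX+\frac{4\mu}{T-1}\Big)+\frac{67T\mu}{t}.$$
Choose $T$, and then $t$, sufficiently large in terms of $\varepsilon$. Then $\mathbb EX\ge\gamma\mu/(2k+4)$, and we augment along all complete paths.

The total gain over all searches is at most $\mu$. After $\lceil(2k+4)/(\gamma\varepsilon)\rceil$ searches, we therefore have $\Pr[|M|\le(1-\varepsilon)\mu]\le\varepsilon$. Thus $\mathbb E|M|\ge(1-2\varepsilon)\mu$, using a number of calls that depends only on $\varepsilon$.

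**Boosting the probability of success.** Run $O(\log n)$ independent copies in parallel and return the largest matching. Rescaling $\varepsilon$ completes the proof of Theorem 1. ∎

## 5 The Upper Bound for Maximal Matching

We now prove Result 2.

**Theorem 2.** With bandwidth $\operatorname{polylog}n$:

1. a maximal matching can be found with high probability in $O(\sqrt{\log n/\log\log n})$ rounds;
2. a vertex cover of expected size at most $(2+o(1))\mu(G)$ can be found in $O(\log\log n)$ rounds.

The fractional matching of Lemma 4.7 settles all but a polynomially small fraction of the high vertices. To use this precision, we need a rounding procedure that preserves it.

### 5.1 Rounding Without Loss

**Lemma 5.1.** Let $y$ be a fractional matching in a graph with a public bipartition $(L,R)$. Suppose that each $y_e$ is a multiple of $n^{-5}$ and is a public function of the endpoints of $e$.

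In one round with bandwidth $\operatorname{polylog}n$, we can compute, with high probability, a distribution over matchings that matches every vertex $v$ with probability exactly $y(v)$.

*Proof.* Ignore edges of value zero and view $y$ as edge weights. All strengths lie in $[n^{-5},1]$. Call a power of two in $[n^{-5}/2,1]$ a **level**. There are $\Lambda=O(\log n)$ levels.

Let $\lambda=c_1\log^2n$ for a sufficiently large constant $c_1$. For every level $k$, use shared randomness to form an unweighted graph $G_k$ containing each edge independently with probability $\min(1,\lambda y_e/k)$. Apply Proposition 3.3 to every $G_k$ with $\kappa=4\lambda$. Let $F$ be the union of the recovered edges. Each vertex also broadcasts its load.

*Step 1: With high probability, $F$ contains every edge of $G_k$ whose strength under $y$ is less than $2k$.*

Starting with the whole vertex set, repeatedly split a part along a cut of weight less than $2k$ in its induced subgraph. Stop when all parts are $2k$-connected. This defines fewer than $n$ cuts, independently of $G_k$, which together contain all edges of strength less than $2k$.

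By the Chernoff bound, each of these cuts contains at most $4\lambda$ edges of $G_k$. Consider any vertex set containing both endpoints of a sampled edge from one of the cuts. The first split that separates this set gives it a cut with at most $4\lambda$ edges of $G_k$. The edge therefore has strength at most $4\lambda$ in $G_k$, and is recovered.

*Step 2: With high probability, $F$ meets every cut in its heavier outgoing direction.*

For a vertex set $U$, let $\mathrm{out}(U)$ be the edges between $U\cap L$ and $R\setminus U$. Let $\mathrm{in}(U)$ be the edges between $L\setminus U$ and $U\cap R$. We claim that, simultaneously for all $U$,
$$y(\mathrm{out}(U))>y(\mathrm{in}(U))\quad\Longrightarrow\quad F\cap\mathrm{out}(U)\ne\emptyset. \tag{4}$$

For a level $k$ and a $k$-strong component $Q$, let $c(k,Q)$ be the weight of the cut induced by $U$ inside $Q$. Let $o(k,Q)$ be the weight of the edges of $\mathrm{out}(U)$ inside $Q$ whose strength lies in $[k,2k)$. Then
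$$\sum_{k,Q}o(k,Q)=y(\mathrm{out}(U)),\qquad \sum_{k,Q}c(k,Q)\le\Lambda\big(y(\mathrm{out}(U))+y(\mathrm{in}(U))\big).$$
Under the hypothesis of (4), some pair $(k,Q)$ therefore has $o(k,Q)>c(k,Q)/(2\Lambda)$.

This cut of $Q$ is nontrivial, so $c(k,Q)\in[\alpha k,(\alpha+1)k)$ for some integer $\alpha\ge1$. The probability that $G_k$ misses all edges counted by $o(k,Q)$ is at most
$$\exp\big(-\lambda\alpha/(2\Lambda)\big)=n^{-\Omega(c_1\alpha)}.$$
These edges depend on $U$ only through $U\cap Q$. By Proposition 3.2, there are $O(n^{2\alpha+2})$ possibilities for that set. A union bound over $k,Q,\alpha$, together with Step 1, proves (4).

*Step 3: The graph $F$ supports the same loads as $y$.*

For $X\subseteq L$, take $U=X\cup N_F(X)$. No edge of $F$ belongs to $\mathrm{out}(U)$. By (4),
$$\sum_{v\in X}y(v)-\sum_{v\in N_F(X)}y(v)=y(\mathrm{out}(U))-y(\mathrm{in}(U))\le0.$$
The total loads on $L$ and $R$ are equal. The weighted form of Hall's theorem therefore gives a fractional matching supported on $F$ with exactly the loads $y(v)$.

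Both $F$ and the loads are public. Every player can compute the same such fractional matching and express it as a convex combination of matchings. ∎

### 5.2 Concluding the Proof of Theorem 2

**Lemma 5.2.** Suppose that $\Delta\ge\Delta_0$, and let $H$ be the set of high vertices. In $O(1)$ rounds with bandwidth $\operatorname{polylog}n$, we can find a set of pairs that is a matching with high probability. After deleting its vertices, the expected number of high vertices is at most $|H|/\sqrt\sigma$.

*Proof.* Obtain $x$ from Lemma 4.7 and condition on it. Choose a uniformly random public bipartition. Give each crossing edge value $2x_e$ and every other edge value zero.

Since $x_e\le1/D$, Hoeffding's inequality shows that all loads change by at most $\sigma^{-3}$ with high probability. Multiply the values by $1-\sigma^{-3}$ and round them down to multiples of $n^{-5}$. The result is a bipartite fractional matching.

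Apply Lemma 5.1 and sample a matching from its distribution. Including all failure events, each vertex $v$ is unmatched with probability at most $s_v+\sigma^{-2}$.

Consider a settled vertex $v$. If $s_v\le2/\sigma$, it is unmatched with probability at most $3/\sigma$. Otherwise, its expected number of unmatched neighbors is at most $2\Delta/\sigma^2$. By Markov's inequality, it then remains high with probability at most $2/\sigma$.

No new high vertices are created. Adding the unsettled vertices, the expected number of remaining high vertices is at most
$$(3/\sigma+1/\sigma^2)|H|\le|H|/\sqrt\sigma.\qquad∎$$

**Maximal matching.** Repeating Lemma 5.2 for $O(\log n/\log\Delta)$ iterations, with $\Delta$ fixed, removes all high vertices with high probability. We may then replace $\Delta$ by $\Delta^{0.999}$. Continue until $\Delta$ falls below
$$\Delta_*:=2^{\sqrt{\log n\,\log\log n}}.$$
The round counts form a geometric series with sum $O(\log n/\log\Delta_*)$.

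Finish by standard edge sampling. Sample each remaining edge with probability $p=\min(1,\log^2n/\Delta)$. With high probability, every vertex has $O(\log^2n)$ sampled edges and can broadcast them all. Add the greedy matching of the sample in a fixed edge order.

Suppose that a vertex stays unmatched with at least $j$ unmatched neighbors. Then the first $j$ of its edges that could have been added at their turn were all unsampled. This has probability at most $(1-p)^j$. Thus, if $p<1$, the maximum degree drops to $O(\Delta/\log n)$ with high probability. If $p=1$, the matching becomes maximal.

The total number of rounds is
$$O\Big(\frac{\log n}{\log\Delta_*}+\frac{\log\Delta_*}{\log\log n}\Big)=O\Big(\sqrt{\frac{\log n}{\log\log n}}\Big).$$

**Vertex cover.** For each value of $\Delta\ge\Delta_0$, apply Lemma 5.2 only four times. Discard the remaining high vertices and replace $\Delta$ by $\Delta^{0.999}$. By (3), this discards at most $4\mu(G)/\sigma$ vertices in expectation. Once $\Delta<\Delta_0$, broadcast the remaining graph and add a maximal matching of it.

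The matched and discarded vertices form a vertex cover. There are $O(\log\log n)$ phases, and the expected number of discarded vertices is $o(\mu(G))$. The matching is valid with high probability, so the cover has expected size at most $(2+o(1))\mu(G)$. This completes the proof of Theorem 2. ∎

## References

- **[ABKNS24]** S. Assadi, S. Behnezhad, C. Konrad, K. K. Naidu, J. Sundaresan. Settling the pass complexity of approximate matchings in dynamic graph streams. arXiv:2407.21005.
- **[AGM12]** K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
- **[AKO20]** S. Assadi, G. Kol, R. Oshman. Lower bounds for distributed sketching of maximal matchings and maximal independent sets. PODC 2020.
- **[AKZ22]** S. Assadi, G. Kol, Z. Zhang. Rounds vs communication tradeoffs for maximal independent sets. FOCS 2022; arXiv:2209.09049.
- **[ANRW15]** N. Alon, N. Nisan, R. Raz, O. Weinstein. Welfare maximization with limited interaction. FOCS 2015.
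- **[BHH19]** S. Behnezhad, M. Hajiaghayi, D. G. Harris. Exponentially faster massively parallel maximal matching. FOCS 2019.
- **[BK15]** A. A. Benczúr, D. R. Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. SIAM J. Comput., 2015.
- **[BO17]** M. Braverman, R. Oshman. A rounds vs. communication tradeoff for multi-party set disjointness. FOCS 2017.
- **[CLMMOS18]** A. Czumaj, J. Łącki, A. Mądry, S. Mitrović, K. Onak, P. Sankowski. Round compression for parallel matching algorithms. STOC 2018.
- **[CLV23]** S. Cao, P. Liang, G. Valiant. One-sided matrix completion from two observations per row. arXiv:2306.04049.
- **[Dav26]** P. Davies-Peck. Distributed approximate maximum matching and minimum vertex cover via generalized graph decomposition. arXiv:2605.13264.
- **[DNO14]** S. Dobzinski, N. Nisan, S. Oren. Economic efficiency requires interaction. STOC 2014.
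- **[GGKMR18]** M. Ghaffari, T. Gouleakis, C. Konrad, S. Mitrović, R. Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. PODC 2018.
- **[GMT15]** S. Guha, A. McGregor, D. Tench. Vertex and hyperedge connectivity in dynamic graph streams. PODS 2015.
- **[II86]** A. Israeli, A. Itai. A fast and simple randomized parallel algorithm for maximal matching. Inf. Process. Lett., 1986.
- **[JST11]** H. Jowhari, M. Sağlam, G. Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. PODS 2011.
- **[KS96]** D. R. Karger, C. Stein. A new approach to the minimum cut problem. J. ACM, 1996.
- **[LMSV11]** S. Lattanzi, B. Moseley, S. Suri, S. Vassilvitskii. Filtering: a method for solving graph problems in MapReduce. SPAA 2011.
- **[Lub86]** M. Luby. A simple parallel algorithm for the maximal independent set problem. SIAM J. Comput., 1986.
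- **[McG05]** A. McGregor. Finding graph matchings in data streams. APPROX 2005.
- **[McS01]** F. McSherry. Spectral partitioning of random graphs. FOCS 2001.
- **[SZ23]** L. Stephan, Y. Zhu. A non-backtracking method for long matrix and tensor completion. arXiv:2304.02077.
- **[Tro12]** J. A. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
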